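\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\CM}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\At}{\widetilde{\mathcal{A}}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Yt}{\widetilde{Y}}
\newcommand{\St}{\widetilde{\Sigma}}
\newcommand{\nh}{\widehat{\nabla}}
\newcommand{\Dh}{\widehat{\Delta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{tr}}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{NB}[defi]{Remark}

\begin{document}

\begin{center}
{\Large \bf Infinitely many nearly K\"ahler structures on $S^3\times S^3$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

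\bigskip

{\small
\noindent{\bf Abstract} -- We prove that $S^3\times S^3$ carries infinitely many strict nearly K\"ahler structures, pairwise non homothetic, none of which has a non zero Killing field. They are obtained from the 3-symmetric structure by collapsing a circle and inserting a family of Atiyah--Hitchin manifolds along a torus. We first solve the Einstein equation, and then show that the Killing spinor of the 3-symmetric space survives the operation. The cones over these manifolds have holonomy $G_2$.
}

\bigskip

\section{Introduction}

Nearly K\"ahler geometry has always been short of examples. An almost Hermitian manifold $(M,g,J)$ is nearly K\"ahler if $(\nabla_XJ)X=0$ for every vector $X$, and it is strict if moreover $\nabla_XJ\neq0$ for $X\neq0$. By a theorem of Nagy \cite{na}, the complete, simply connected, strict ones are Riemannian products of three kinds of factors: \\
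(i) homogeneous spaces, which are 3-symmetric by \cite{bu}, \\
(ii) twistor spaces of positive quaternion-K\"ahler manifolds, \\
(iii) manifolds of dimension 6.

The first class was listed by Wolf and Gray \cite{wo}, and Butruille \cite{bu2} constructed complex twistor spaces over its inner members. The LeBrun--Salamon conjecture, of which proofs have recently been announced (see \cite{hlw,op}), implies that the second class is contained in the first. There remains dimension 6, whose special role is stressed at the end of \cite{bu2}. In this dimension a strict nearly K\"ahler metric is Einstein, it has a Killing spinor, and after normalization its cone has holonomy contained in $G_2$.

To our knowledge, the literature contains six compact, simply connected examples of dimension 6. Four are the 3-symmetric spaces $S^6$, $S^3\times S^3$, $\CM P(3)$ and $SU(3)/T^2$. The two others, on $S^6$ and $S^3\times S^3$, were found by Foscolo and Haskins \cite{fh} and have cohomogeneity one. The homogeneous examples cannot be deformed \cite{mns,ms,fo2}, and the search for new ones has concentrated on torus actions \cite{mn,rs,di}. Two basic questions are whether a given manifold can carry infinitely many nearly K\"ahler structures, and whether a simply connected example must have continuous symmetries. We answer both.

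\begin{theo}\label{main}
The manifold $S^3\times S^3$ carries infinitely many strict nearly K\"ahler structures whose metrics are pairwise non homothetic and have finite isometry group. When they are normalized by $\Ric=5g$, their volumes tend to zero and their cones have holonomy equal to $G_2$.
\end{theo}

Infinitely many \emph{Einstein} metrics on $S^3\times S^3$, of cohomogeneity one, were constructed by B\"ohm \cite{bo}. Ours come from a different mechanism. The 3-symmetric space $M=S^3\times S^3$ has a group of automorphisms $O(2)$ whose identity component acts freely. The quotient of $M$ by the dihedral subgroup of order $2N$ is a nearly K\"ahler orbifold of small volume, fibred over $M/O(2)$. The singular set of $M/O(2)$ is a 2-torus $\Sigma$, of codimension 3. We twist the circle fibration by a monopole located on $\Sigma$. After this the total space can be closed up smoothly by the product of $\Sigma$ with the Atiyah--Hitchin manifold \cite{ah}. The result is a manifold $M_N$, and Theorem \ref{main} follows from a more precise statement.

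\begin{theo}\label{precise}
For every sufficiently large even integer $N$, the compact manifold $M_N$ has a strict nearly K\"ahler structure with $\Ric=5g$. Its universal cover $\Mt_N$ is a double cover, and \\
(i) $\Mt_N$ has no non zero Killing field; \\
(ii) $N\,\Vol(\Mt_N)$ tends to $\Vol(M)$ as $N\to\infty$; \\
(iii) $\Mt_N$ is diffeomorphic to $S^3\times S^3$ if $N\equiv2 \pmod 4$, and has Betti numbers $b_2=1$, $b_3=4$ if $N\equiv0 \pmod 4$.
\end{theo}

This use of the Atiyah--Hitchin manifold comes from physics, where it describes orientifold 6-planes (see Sen \cite{se}). The closest mathematical work is Foscolo's construction \cite{fo} of hyperk\"ahler metrics on the K3 surface collapsing to $T^3/\ZM_2$, from which we borrow the geometric picture. Families of gravitational instantons were glued along a submanifold by Joyce and Karigiannis \cite{jk}, in a non collapsed situation, and complete $G_2$-manifolds with dihedral ends appear in \cite{fhn}. Our analytic tools (Bianchi gauge, weighted spaces, estimates by blow-up) are the usual ones. However, we do not solve the nearly K\"ahler equations directly. We solve the Einstein equation and then recover the Killing spinor from a spectral gap. For parallel spinors, persistence under Einstein deformations is known in great generality \cite{wa,dww}. For Killing spinors it can fail \cite{vc}, and we depend on the knowledge of the spectrum of $M$ due to Moroianu, Semmelmann \cite{ms,ms2} and Schwahn \cite{sc}.

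Section 2 introduces three elliptic operators, which govern Killing fields, Einstein metrics and Killing spinors. In section 3 we prove that they have no $O(2)$-invariant kernel on $M$, and in section 4 that their common model has no decaying kernel on the product of $\RM^2$ with the Atiyah--Hitchin manifold. Section 5 contains the construction of $M_N$, of its spin structure, and the identification of its universal cover. In section 6 we invert the three operators uniformly in $N$ and obtain the Einstein metrics. The Killing spinor is found in section 7.

\section{Preliminaries}

From now on, nearly K\"ahler manifolds are strict, of dimension 6, and normalized by $\Ric=5g$.

Let $(X,g)$ be a Riemannian spin 6-manifold and $S$ its real spinor bundle, of rank 8. The cone over $X$ is $(\RM_+\times X,\,ds^2+s^2g)$. Its cotangent and spinor bundles restrict on $X=\{s=1\}$ to $\RM\oplus T^*$ and $S$. We write $\nh$ for the restriction to $X$ of its Levi-Civita connection. The $\nh$-parallel sections of $S$ are Killing spinors.

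\begin{theo}[Grunewald \cite{gr}, B\"ar \cite{ba}]\label{spinor}
A non zero parallel spinor on the cone determines a nearly K\"ahler structure on $(X,g)$. Conversely, a nearly K\"ahler manifold has a canonical $SU(3)$-structure, which defines a spin structure and a $\nh$-parallel unit spinor. If the manifold is compact, simply connected and is not the round sphere, its cone has holonomy $G_2$.
\end{theo}

On every bundle associated with the frame bundle or the spin structure of a Riemannian manifold, there is a \emph{standard Laplacian}
\[ \Delta=\nabla^*\nabla+q(R),\qquad q(R)=\sum_{i<j}(e_i\wedge e_j)_*R_{e_i,e_j}, \]
the signs being such that $q(R)=\Ric$ on 1-forms. It is the Hodge Laplacian on forms and the Lichnerowicz Laplacian on symmetric tensors. It commutes with parallel bundle maps, so it depends only on the holonomy representation \cite{sw}. On an Einstein manifold it commutes with the divergence of 1-forms and of 2-tensors.

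\begin{lemm}\label{commute}
On a Ricci-flat spin manifold, $\Delta=\nabla^*\nabla$ on 1-forms and on spinors, and $\Delta\nabla\psi=\nabla\Delta\psi$ for every spinor field $\psi$.
\end{lemm}

\begin{proof}
On spinors $q(R)$ is a multiple of the scalar curvature, whence the first assertion. On $T^*\otimes S$, only the mixed terms of $q(R)$ remain:
\begin{equation}\label{mixed}
(q(R)u)(e_j)=2\sum_iR_{e_i,e_j}\,u(e_i),
\end{equation}
where $R_{X,Y}=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. The same formula holds on $T^*\otimes T^*$. Since $\Ric$ and the divergence of $R$ vanish, the Ricci identity gives
\[ \sum_i\nabla_i\nabla_i\nabla_j\psi=\sum_i\nabla_j\nabla_i\nabla_i\psi+2\sum_iR_{e_i,e_j}\nabla_i\psi, \]
which is the second assertion.
\end{proof}

A section over the cone has \emph{degree} $\nu$ if it is of the form $s^\nu u$, where $u$ is parallel along the rays. Then $u$ is determined by its restriction to $X$, and
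\begin{equation}\label{cone}
\Delta(s^\nu u)=s^{\nu-2}\big(\Dh u-\nu(\nu+5)u\big),\qquad \Dh=\nh^*\nh+q(\widehat R).
\end{equation}
Here $\widehat R$ is the curvature of the cone along $X$. It vanishes on $\partial_s$, and on $TX$ it is the difference between $R$ and the tensor of constant curvature 1.

\begin{defi}
On any Riemannian spin 6-manifold we set
\[
\begin{array}{ll}
P_1=\Delta-10 & \text{on } T^*,\\
P_2=\Delta-10 & \text{on } \mathrm{Sym}^2T^*,\\
P_3=\Dh+4 & \text{on } (\RM\oplus T^*)\otimes S.
\end{array}
\]
\end{defi}

These operators are elliptic and self-adjoint. Each differs from the standard Laplacian of the 6-manifold by terms $A(\nabla u)+A'(u)$, where $A$ and $A'$ have universal constant coefficients in orthonormal frames. By (\ref{cone}), the kernel of $P_3$ consists of the harmonic sections of degree $-1$ of $T^*\otimes S$ over the cone.

\section{The 3-symmetric space $S^3\times S^3$}

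Let $M=G/H$, where $G=Sp(1)^3$ and $H$ is the diagonal subgroup. The metric $g$ defined by $-\frac1{12}$ times the Killing form is nearly K\"ahler. The group $G$ preserves the $SU(3)$-structure and the spinor $\psi_0$ of Theorem \ref{spinor}. We identify $M$ with the set of pairs of unit quaternions, the action being
\[ (g_1,g_2,g_3)\cdot(a,b)=(g_1ag_3^{-1},\,g_2bg_3^{-1}). \]
Consider the circle $S^1=\{(e^{2it},e^{3it},e^{it})\}$ and the element $\sigma=(j,j,j)$. Write $a=a_1+a_2j$ and $b=b_1+b_2j$. The circle acts on $(a_1,a_2,b_1,b_2)\in\CM^4$ with weights $(1,3,2,4)$, and $\sigma$ acts by complex conjugation. Together they generate a group $O(2)$ of automorphisms. Since $1$ and $3$ are prime to $2$ and $4$, the circle acts freely.

Let $B=M/S^1$, and let $L\to B$ be the associated Hermitian line bundle. Let $\xi$ be the generator of the action and $\ell=|\xi|$. Then
\[ g=g_B+\ell^2\theta^2, \]
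where $\theta$ is a connection form. The Euclidean bundle
\[ E=TM/S^1=TB\oplus\RM\,\xi \]
over $B$ inherits the spin structure of $M$ and the spinor $\psi_0$. The involution $\sigma$ acts on $B$, on $E$ and on this spin structure; it fixes $\psi_0$ and reverses $\xi$. It also defines a \emph{Real structure} on $L$, that is, an antilinear isometric involution covering $\sigma:B\to B$.

\begin{lemm}\label{torus}
The manifold $B$ is simply connected, $H_2(B;\ZM)=\ZM$, and $c=c_1(L)$ generates $H^2(B;\ZM)$. The fixed set $\Sigma$ of $\sigma$ in $B$ is a 2-torus. It is null-homologous and its normal bundle is trivial.
\end{lemm}

\begin{proof}
The first sentence holds because $M$ is 2-connected. The fixed set of $\sigma$ in $M$ is the torus $\St=S^1\times S^1$ of real points. If $\sigma p=t\cdot p$, then $\frac t2\cdot p\in\St$. So $\Sigma$ is the image of $\St$, that is, its quotient by the translation $t=\pi$. In particular $L|_\Sigma$ is the complexification of the real line bundle defined by the connected double cover $\St\to\Sigma$. Hence $c$ vanishes on $\Sigma$ and $[\Sigma]=0$. Finally $E$ is spin and $T\Sigma$ is trivial, so the normal bundle has $w_1=w_2=0$. Such a bundle of rank 3 over a surface is trivial.
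\end{proof}

Let $\Omega(\mu)$ be the space of coclosed primitive $(1,1)$-forms on $M$ with $\Delta\varphi=\mu\varphi$. We use the following known facts.

\begin{theo}[Moroianu, Semmelmann; Schwahn]\label{spectrum}
\mbox{}\\
(i) On functions and on coclosed primitive $(1,1)$-forms, $\Delta$ coincides with the Casimir operator of $G$. Moreover $\Omega(12)=0$. \\
(ii) If $K\neq0$ is a Killing field, then $K$ and $JK$ have Casimir eigenvalue $12$, and $JK$ is not Killing. \\
(iii) On trace-free, divergence-free symmetric 2-tensors, the eigenspaces of $\Delta$ for the eigenvalues $10$ and $6$ are isomorphic, respectively, to
\[ \Omega(2)\oplus\Omega(6)\oplus\Omega(12)\quad\text{and}\quad\Omega(0)\oplus\Omega(2)\oplus\Omega(6). \]
\end{theo}

Parts (i) and (ii) are in \cite{ms}. Part (iii) is \cite[Theorem 5.1]{ms2} together with \cite[Lemmas 3.1 and 3.2]{sc}.

With our normalization, the Casimir eigenvalues of $G$ are the numbers $\frac32\sum_{i=1}^3k_i(k_i+2)$, where the $k_i\geq0$ are integers. They do not include $2$, $6$ or $10$. Also $\Omega(0)=0$, since $b_2(M)=0$. Thus $10$ is not an eigenvalue on functions, and all the spaces in (iii) vanish. The eigenvalue $12$ belongs to the three adjoint representations only. Each occurs twice in the vector fields, since the isotropy representation is $\RM^3\oplus\RM^3$. By (ii) the space of Killing fields has dimension at most $9$, so it is $\mathfrak{sp}(1)^3$.

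\begin{prop}\label{nondeg}
On $M$, the operators $P_1$ and $P_2$ are injective on $O(2)$-invariant sections, and $P_3$ is injective.
\end{prop}

\begin{proof}
Let $\alpha$ be an invariant 1-form with $\Delta\alpha=10\alpha$. Its divergence is an eigenfunction for the eigenvalue $10$, so it vanishes. A coclosed 1-form with $\Delta\alpha=2\Ric(\alpha)$ is dual to a Killing field. The elements of $\mathfrak{sp}(1)^3$ fixed by our circle form the subalgebra $(i\RM)^3$, on which $\sigma$ acts by $-1$. Hence $\alpha=0$.

If $h$ is invariant and $P_2h=0$, then its trace and its divergence vanish by the above, and $h=0$ by Theorem \ref{spectrum}.

For $P_3$ we work on the cone, which has holonomy $G_2$. On functions and 1-forms $\Dh=\nh^*\nh$ is non negative. By (\ref{cone}), harmonic functions and 1-forms of degree $-1$ or $-2$ vanish. Harmonic 1-forms of degree $0$ are parallel, so they vanish too. Now $S\simeq\RM\oplus T^*$ under $G_2$, and
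\[ T^*\otimes S\simeq\RM\oplus T^*\oplus T^*\oplus\mathfrak g_2\oplus\mathrm{Sym}^2_0T^*. \]
It remains to consider a harmonic 2-tensor $u$ of degree $-1$, with values in $\mathfrak g_2\subset\Lambda^2$ or in $\mathrm{Sym}^2_0T^*$.

The divergence of $u$ is a harmonic 1-form of degree $-2$, so it is zero. The covariant derivative of $s\partial_s$ is the identity, and the curvature vanishes on $\partial_s$. Using (\ref{mixed}), we get
\[ \nabla^*\nabla(s\partial_s\lrcorner\,u)=s\partial_s\lrcorner\,\nabla^*\nabla u-2\sum_i e_i\lrcorner\,\nabla_{e_i}u=0. \]
Thus $s\partial_s\lrcorner\,u$ is harmonic of degree $0$, and it vanishes. So the restriction of $u$ to $s=1$ is a tensor on $M$, with zero trace and divergence.

For such a tensor, the formulas $\nh_XY=\nabla_XY-g(X,Y)\partial_s$ and $\nh_X\partial_s=X$ give $\nh^*\nh u=\nabla^*\nabla u+2u$. For constant curvature 1 in dimension 6, the endomorphism $q$ equals $12$ on $\mathrm{Sym}^2_0T^*$ and $8$ on $\Lambda^2$. Therefore $\Dh u=-4u$ means $\Delta u=6u$ in the symmetric case, and $\Delta u=2u$ in the skew-symmetric case. In the first case $u=0$ by Theorem \ref{spectrum}. In the second, $u$ has values in the stabilizer $\mathfrak{su}(3)$ of $\partial_s$ in $\mathfrak g_2$, so $u\in\Omega(2)=0$.
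\end{proof}

\section{The Atiyah--Hitchin manifold}

We write $U(\cdot)$ for the unit circle bundle of a Hermitian line bundle. Let $\Gamma=\{1,I_1,I_2,I_3\}\subset SO(3)$, where $I_k$ is the half-turn about the $k$-th axis. Define a line bundle $Q_0$ over $\RM^3\setminus0$ by
\[ U(Q_0)=SO(3)\times\RM_+\longrightarrow\RM^3\setminus0,\qquad (A,r)\longmapsto x=rAe_3. \]
It is the pull-back of $TS^2$ and has degree 2. Right multiplication by $I_1$ is a Real structure covering $x\mapsto-x$, which we also call $\sigma$. The $SO(3)$-invariant connection of $TS^2$ induces a connection form $\vartheta$ on $U(Q_0^2)$, with $\sigma^*\vartheta=-\vartheta$. All these data are invariant under dilations, and
\[ U(Q_0^2)/\sigma=SO(3)/\Gamma\times\RM_+. \]

We recall from \cite{ah,gm} the properties of the Atiyah--Hitchin manifold $(\A,g_\A)$; see also \cite[section 3]{fo}. It is a complete hyperk\"ahler 4-manifold with an isometric action of $SO(3)$. It is a plane bundle over the singular orbit $\RM P(2)$, whose isotropy group is the stabilizer of the first axis. The other orbits are $SO(3)/\Gamma$. The complement $\A_\infty$ of a compact set is equivariantly identified with the part $r>r_0$ of $U(Q_0^2)/\sigma$, and there
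\begin{equation}\label{AH}
g_\A=\Big(1-\frac2r\Big)|dx|^2+\Big(1-\frac2r\Big)^{-1}\vartheta^2,
\end{equation}
up to terms which decay exponentially with all their derivatives. So the curvature is $O(r^{-3})$ and the volume growth is cubic. We extend $r$ to a smooth positive function on $\A$, with $r\leq r_0$ outside $\A_\infty$. The universal cover $\At$ is a plane bundle over $S^2$, on which the deck transformation acts antipodally. Its end is the part $r>r_0$ of $U(Q_0)/\sigma$, where the deck transformation is $-1\in U(1)$.

We always give $\A$ the spin structure defined by its hyperk\"ahler structure. The coframe $(dx_1,dx_2,dx_3,\vartheta)$ changes sign under $\sigma$, so it reduces the structure group of $\A_\infty$ to $\{\pm1\}\subset SO(4)$. The two lifts $\pm e_1e_2e_3e_4\in Spin(4)$ of $-1$ have order two, and they define two spin structures $\mathfrak s_\pm$ on $\A_\infty$.

\begin{lemm}\label{sign}
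The spin structure of $\A$ restricts on $\A_\infty$ to $\mathfrak s_+$ or to $\mathfrak s_-$.
\end{lemm}

\begin{proof}
The fibres of $\A_\infty\to\RM P(2)\times(r_0,\infty)$ have bounded length. In the above coframe, once orthonormalized, the Levi-Civita connection form is $O(r^{-2})$. So the spinor holonomy of $\mathfrak s_+$ around a fibre tends to $1$ as $r\to\infty$. The holonomy of the hyperk\"ahler spin structure is the same up to sign, and it fixes a non zero spinor. Hence the sign is $+$. The difference of the two spin structures, a class in $H^1(\A_\infty;\ZM_2)$, thus vanishes on the fibre and comes from $\RM P(2)$. The only non zero such class is the difference between $\mathfrak s_+$ and $\mathfrak s_-$.
\end{proof}

\begin{lemm}\label{noform}
A closed anti-self-dual 2-form $\varphi$ on $\A$ with $|\varphi|=O(r^{-1/4})$ is zero.
\end{lemm}

\begin{proof}
We first improve the decay. The refined Kato inequality \cite{sea} reads $|d|\varphi||^2\leq\frac23|\nabla\varphi|^2$. With the Weitzenb\"ock formula, it shows that $f=|\varphi|^{1/2}$ satisfies $\Delta f\leq Cr^{-3}f$ where $f>0$. On the other hand, by (\ref{AH}),
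\[ \Delta r^{-a}=a(1-a)r^{-a-2}+O(r^{-a-3}). \]
So there is an $r_1$ such that $b=\kappa r^{-4/5}+\kappa'r^{-1/10}$ satisfies $\Delta b>Cr^{-3}b$ on $r\geq r_1$, for all $\kappa,\kappa'>0$. Fix $\kappa$ so that $f\leq\kappa r^{-4/5}$ on $r=r_1$. The quotient $f/b$ tends to $0$ at infinity. If its maximum $k$ on $r\geq r_1$ exceeded $1$, then $f-kb$ would have an interior maximum equal to $0$, at which
\[ 0\leq\Delta(f-kb)<Cr^{-3}(f-kb)=0. \]
Hence $f\leq b$. Letting $\kappa'\to0$ we find $|\varphi|=O(r^{-8/5})$, so $\varphi\in L^2$.

The rest is an argument of Hitchin \cite{hi}. The space $\mathcal H$ of closed and coclosed $L^2$ 2-forms is a unitary representation of $SO(3)$. Let $\varphi$ belong to a finite dimensional subrepresentation, and let $K$ be a Killing field of the action, so that $|K|\leq Cr$. The Lie derivative $\varphi'=d(K\lrcorner\,\varphi)$ lies in $\mathcal H$. Integrating by parts against a cut-off function of $r/T$ gives
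\[ \int_{r\leq T}|\varphi'|^2\leq C\int_{T\leq r\leq2T}|\varphi|\,|\varphi'|\longrightarrow0\qquad(T\to\infty). \]
So $SO(3)$ acts trivially on $\mathcal H$. But $\Gamma$ acts on the tangent space $\RM\oplus\mathfrak{so}(3)$ at a principal point by four distinct real characters, and therefore fixes no non zero 2-form. Hence $\mathcal H=0$.
\end{proof}

\begin{prop}\label{liouville}
Let $u$ be a section of $T^*$, $\mathrm{Sym}^2T^*$ or $(\RM\oplus T^*)\otimes S$ over $\RM^2\times\A$. If $\Delta u=0$ and $|u|\leq Cr^{-1/4}$, then $u=0$. The same holds for 1-forms on $\RM^2\times\At$.
\end{prop}

\begin{proof}
By interior estimates, the derivatives of $u$ are also $O(r^{-1/4})$.

Suppose first that $u$ has values in a bundle on which $\Delta=\nabla^*\nabla$. Take a sequence along which $|u|$ tends to its supremum. If $u\neq0$, then $r$ is bounded along this sequence. Translating in $\RM^2$ and passing to a limit, we may assume that the supremum is attained. The subharmonic function $|u|^2$ is then constant, which contradicts the decay. This settles the case of 1-forms, also on $\RM^2\times\At$.

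Orient $\A$ so that the K\"ahler forms are self-dual. The holonomy group is $SU(2)$; let $V$ be its standard representation. The complexifications of $T^*$ and $S$ are sums of copies of $\CM$ and $V$. Those of our three bundles are therefore sums of copies of $\CM$, $V$ and $\mathrm{Sym}^2V=\Lambda^2_-\A\otimes\CM$. On the first two, $\Delta=\nabla^*\nabla$. So we may assume that $u$ is a 2-form on $\RM^2\times\A$ with values in $\Lambda^2_-\A$. Then $d^*u$ is a decaying harmonic 1-form, and it vanishes. It follows that the restriction of $u$ to each slice $\{y\}\times\A$ is coclosed, hence closed, and Lemma \ref{noform} applies.
\end{proof}

\begin{NB}
Lemma \ref{noform} is false on $\At$, which has an $L^2$ harmonic form \cite{hi}. This is why the equations will be solved on $M_N$, and only then lifted to $\Mt_N$.
\end{NB}

\section{Surgery along a torus}

\subsection{Construction of $M_N$}

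Choose an orthonormal frame $(e_1,e_2,e_3)$ of the normal bundle of $\Sigma$ in $B$, and put $e_4=\xi/\ell$. Along $\Sigma$, the involution $\sigma$ acts on $E$ by $1$ on $T\Sigma$ and by $-1$ on the $e_k$. So it acts on the spin structure of $E$ as $\pm e_1e_2e_3e_4$. The sign is constant, and it changes if $e_1$ is replaced by $-e_1$. \emph{We choose the frame so that this sign is the one given by Lemma \ref{sign}.}

The exponential map identifies a neighbourhood of $\Sigma$, which we call the tube, with
\[ \{(y,x)\in\Sigma\times\RM^3\ |\ |x|<2\rho_0\},\qquad\sigma(y,x)=(y,-x). \]
The complement $B^\circ=B\setminus\Sigma$ is simply connected. Since $[\Sigma]=0$, the exact sequence of the pair $(B,B^\circ)$ and the Thom isomorphism give
\[ H^2(B^\circ;\ZM)=\ZM c\oplus\ZM\lambda, \]
where $\lambda$ has degree 1 on the spheres $\{y\}\times S^2$ linking $\Sigma$. For the same reason, $c$ and $\lambda$ form a basis of $H^2(B^\circ)$ with coefficients in any field. We have $\sigma^*c=-c$ and $\sigma^*\lambda=-\lambda+kc$ for some integer $k$. As $\sigma$ is an involution, $k=0$. Thus
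\begin{equation}\label{minus}
\sigma^*=-1\quad\text{on }H^2(B^\circ).
\end{equation}

\begin{lemm}
There is a Real line bundle $Q$ over $B^\circ$, with $c_1(Q)=2\lambda$, whose restriction to the punctured tube is isomorphic, as a Real bundle, to the pull-back of $Q_0$.
\end{lemm}

\begin{proof}
Let $F$ be a line bundle with $c_1(F)=\lambda$, and let $Q=F\otimes\overline{\sigma^*F}$, with the Real structure which exchanges the factors. Then $c_1(Q)=2\lambda$ by (\ref{minus}). On the punctured tube, $F=F_1\otimes F_2$, where $F_1$ comes from $\Sigma$ and $F_2$ from $S^2$. The Real bundle $F_1\otimes\overline{F_1}$ is trivial, so $Q$ comes from a Real bundle of degree 2 over $S^2$.

Two Real structures on a line bundle over $S^2$, covering the antipodal map, differ by a map $\RM P(2)\to U(1)$. This map has a square root, and multiplication by the square root conjugates one structure to the other. So our bundle over $S^2$ is isomorphic to $Q_0$.
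\end{proof}

Fix a unitary connection on $Q$, compatible with $\sigma$ and equal to that of $Q_0$ for $|x|\leq\rho_0$. Let $N=2m$ be a large even integer, and set
\[ \eps=\frac1N,\qquad Y_N=U(L^N\otimes Q^2)/\sigma,\qquad\Yt_N=U(L^m\otimes Q)/\sigma. \]
These are circle bundles over $B^\circ/\sigma$, and squaring is a double cover $\Yt_N\to Y_N$. Let $\Theta_N$ be the connection form of $U(L^N\otimes Q^2)$.

The torus $\St$ defines a $\sigma$-invariant unit section of $L^2$ over $\Sigma$. We extend it to the tube by radial parallel transport, and call $2\eta$ the connection form of $L^2$ in this trivialization. The form $\eta$ vanishes on radial vectors and is odd under $\sigma$, so it is zero at the points of $\Sigma$. For $|x|\leq\rho_0$ we have now identified $Y_N$ with a part of $\Sigma\times U(Q_0^2)/\sigma$, and
\begin{equation}\label{Theta}
\eps\Theta_N=\eps\vartheta+\eta.
\end{equation}

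\begin{defi}
Write $\ell(y)$ for the value of $\ell$ at $y\in\Sigma$. The compact manifold $M_N$ is the union of the outer piece $Y_N\setminus\{|x|\leq\eps\ell(y)r_0\}$ and of the inner piece $\{\eps\ell(y)r<\rho_0\}\subset\Sigma\times\A$. They are glued along the neck $\eps\ell(y)r_0<|x|<\rho_0$ by the dilation $x=\eps\ell(y)x'$, where $x'$ is the coordinate on $\A_\infty$.
\end{defi}

The connection $\Theta_N$ identifies the tangent bundle of $U(L^N\otimes Q^2)$ with the pull-back of $E$, the generator of the circle action being sent to $\eps\xi$. This is compatible with $\sigma$. So $Y_N$ inherits from $E$ a metric, a spin structure and a unit spinor $\psi_0$.

\begin{lemm}\label{spin}
The spin structure of the outer piece extends to $M_N$. On the inner piece, the extension is the product of a spin structure of $\Sigma$ with that of $\A$.
\end{lemm}

\begin{proof}
On the neck, the identification of the tangent bundle with $E$ is homotopic to the one given by $T\Sigma$ and the coframe $(dx',\vartheta)$. By our choice of the frame $(e_1,e_2,e_3)$, the spin structure of $Y_N$ agrees with that of $\A$ on each slice $\{y\}\times\A_\infty$ of the neck. So it differs from a product spin structure by a class in $H^1(\Sigma\times\A_\infty;\ZM_2)$ which comes from $\Sigma$. We absorb this class in the spin structure of $\Sigma$.
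\end{proof}

\subsection{The universal cover}

Over the tube, $L$ is the complexification of the real line bundle defined by $\St$. Hence the restriction of $\Yt_N$ to the neck is a part of $(\St\times U(Q_0)/\sigma)/\ZM_2$, where $\ZM_2$ acts on $\St$ by the deck transformation and on $U(Q_0)$ by $(-1)^m$. So $\Yt_N$ extends to a double cover $\Mt_N$ of $M_N$, whose inner piece lies in $(\St\times\At)/\ZM_2$.

\begin{prop}\label{topology}
The manifold $\Mt_N$ is simply connected. It is diffeomorphic to $S^3\times S^3$ if $m$ is odd. It has $b_2=1$ and $b_3=4$ if $m$ is even.
\end{prop}

\begin{proof}
Write $Z=\Mt_N$, $\Yt=\Yt_N$ and $X=U(L^m\otimes Q)$. The submanifold $W=(\St\times S^2)/\ZM_2$ of $Z$ is connected, of codimension 2, and its complement is diffeomorphic to $\Yt$. The manifold $W$ is orientable exactly when $m$ is even. As $Z$ is orientable, the same holds for the normal bundle of $W$. Both $W$ and $\Yt$ have Euler characteristic zero, so $\chi(Z)=0$.

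The group $\pi_1(B^\circ/\sigma)=\ZM_2$ is generated by a loop in a projective plane linking $\Sigma$. So $\pi_1(\Yt)$ is generated by loops in the circle bundle over this plane. They lie in a single copy of $\At$, which is simply connected. Since $\pi_1(\Yt)\to\pi_1(Z)$ is onto, $Z$ is simply connected.

Take coefficients in a field of characteristic different from 2. By the Gysin sequence, $H^2(B^\circ)\to H^2(X)$ is onto. So (\ref{minus}) gives $H^2(\Yt)=H^2(X)^\sigma=0$. Also $H^1(\Yt)=0$, because $\pi_1(\Yt)$ is finite by the previous paragraph. Hence $H^2(Z)\simeq H^2(Z,\Yt)$. By the Thom isomorphism, this space has dimension 1 if $m$ is even and 0 if $m$ is odd. With $\chi(Z)=0$, this proves the last assertion.

Now let $m$ be odd, and take coefficients in $\ZM_2$. The Euler class $mc+2\lambda$ of $X$ reduces to $c$. So $H^1(X)=0$, and $H^2(X)$ is generated by the pull-back of $\lambda$. The spectral sequence of the covering $X\to\Yt$ gives an exact sequence
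\[ 0\to H^2(\RM P(\infty))\to H^2(\Yt)\to H^2(X)\xrightarrow{\ d_3\ }H^3(\RM P(\infty)), \]
and there is a similar one for $B^\circ\to B^\circ/\sigma$. The class $\lambda$ does not come from $B^\circ/\sigma$, since it is non zero on a linking sphere, whereas $S^2\to\RM P(2)$ induces zero on $H^2$. Thus $d_3\lambda\neq0$ for $B^\circ$, and by naturality also for $X$. Therefore $H^2(\Yt)$ is generated by $w^2$, where $w\in H^1(\Yt)$ is the class of the covering $X$.

Consider the exact sequence
\[ 0\to H^1(\Yt)\xrightarrow{\ \partial\ }H^2(Z,\Yt)\to H^2(Z)\to H^2(\Yt)\xrightarrow{\ \partial\ }H^3(Z,\Yt). \]
The group $H^2(Z,\Yt)$ is generated by the Thom class $\tau$ of $W$, so $\partial w=\tau$. Then
\[ \partial(w^2)=\partial\,\mathrm{Sq}^1w=\mathrm{Sq}^1\tau=w_1\cup\tau\neq0, \]
where $w_1$ is the first Stiefel--Whitney class of the normal bundle of $W$. Hence $H^2(Z;\ZM_2)=0$.

For $m$ odd, $H^2(Z)$ thus vanishes with coefficients in every field, so $Z$ is 2-connected. Moreover $b_3=2$, since $\chi(Z)=0$. A closed, smooth, 2-connected 6-manifold is diffeomorphic to the connected sum of $b_3/2$ copies of $S^3\times S^3$ \cite{sm,wal}.
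\end{proof}

\section{Einstein metrics}

In this section and the next, constants do not depend on $N$.

\subsection{Approximate solutions}

On the outer and inner pieces of $M_N$ we have the metrics
\[ g_{\rm out}=g_B+\eps^2\ell^2\Theta_N^2,\qquad g_{\rm in}=g_\Sigma+\eps^2\ell(y)^2g_\A, \]
where $g_\Sigma$ is induced by $g_B$. The first is the metric inherited from $E$. Let $\rho=\eps\ell(y)r$ on the inner piece, and $\rho=\rho_0$ elsewhere. Thus $\rho=|x|$ on the neck, and $\rho\geq\eps/C$ everywhere. Fix a smooth function $\chi:\RM\to[0,1]$, equal to 0 on $(-\infty,1]$ and to 1 on $[2,\infty)$, and set
\[ g_N=\chi(\rho/\sqrt\eps)\,g_{\rm out}+\big(1-\chi(\rho/\sqrt\eps)\big)\,g_{\rm in}. \]

The circle fibres are short, so we unroll them, and our charts will be immersions. Over a small ball of $B^\circ$, trivialize $L$ and $Q$, with connection forms $\eta_L$ and $\eta_Q$. We take the trivializations from a fixed finite family, those of $Q$ being invariant under dilations near $\Sigma$. Let $z\in\RM$ be $\eps$ times the angle in the fibre of $L^N\otimes Q^2$. Then
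\begin{equation}\label{local}
\eps\Theta_N=dz+\eta_L+2\eps\eta_Q,\qquad\text{whereas}\qquad\theta=dt+\eta_L\ \text{ on }M.
\end{equation}
At a point $p$ outside $\{r\leq2r_0\}$, we use $z$ and coordinates of $B$ (in the tube, $y$ and $x$), centred at $p$ and divided by $\rho(p)$. At a point of $\{r\leq2r_0\}$, we use coordinates of $\Sigma$ divided by $\eps$, and a chart of $\A$ from a fixed finite family. All these charts are defined on a ball of $\RM^6$ of fixed radius, on which $\rho$ is comparable to $\rho(p)$.

For a covariant $k$-tensor $u$, we write $u=O(f)$ if the components of $\rho(p)^{-k}u$ in the chart at $p$, and their derivatives of any given order, are bounded by a constant times $f(p)$.

\begin{lemm}\label{approx}
In these charts, the metrics $\rho(p)^{-2}g_N$ are uniformly equivalent to the Euclidean metric and have uniformly bounded derivatives. Where $\rho\geq2\sqrt\eps$, the identification $z=t$ gives $g_N=g+O(\eps/\rho)$. Finally,
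\[ \Ric(g_N)-5g_N=O(\sqrt\eps\,\rho^{-2}). \]
\end{lemm}

\begin{proof}
On the neck, let $g_{\rm neck}=g_\Sigma+|dx|^2+\eps^2\ell(y)^2\vartheta^2$. We have $g_B=g_\Sigma+|dx|^2+O(\rho)$, $\ell=\ell(y)+O(\rho)$ and $\eta=O(\rho)$. We also have $\eps\ell(y)\,dx'=dx-x\,d\log\ell(y)$. So (\ref{Theta}) and (\ref{AH}) give
\begin{equation}\label{neck}
g_{\rm out}=g_{\rm neck}+O(\rho),\qquad g_{\rm in}=g_{\rm neck}+O(\rho+\eps/\rho).
\end{equation}
The first assertion follows on the part of the neck where $\rho$ and $\eps/\rho$ are small. It is clear where $r$ is bounded, and follows from (\ref{local}) where $\rho$ is bounded below. The second assertion follows from (\ref{local}), since $\eta_Q=O(1/\rho)$. As $\Ric(g)=5g$, it implies the third where $\rho\geq2\sqrt\eps$.

Where $\rho\leq C\sqrt\eps$, we have $g_N=g_{\rm in}+O(\sqrt\eps)$ by (\ref{neck}). In the chart at a point above $y_0\in\Sigma$, freezing the coefficients of $g_\Sigma$ and $\ell$ at $y_0$ changes $g_{\rm in}$ by $O(\rho)$ and makes it Ricci-flat. Hence $\Ric(g_N)=O(\sqrt\eps\,\rho^{-2})$ there, and $5g_N=O(1)$ is smaller than this.
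\end{proof}

\subsection{The linear estimate}

For a section $u$ of one of our bundles, set
\[ \|u\|_{k,a}=\sup_{p}\ \rho(p)^a\,|u|_{C^{k,1/2}}. \]
The H\"older norm is taken in the chart at $p$, on the ball of half the radius. It is applied to the components of $u$ in the $g_N$-orthonormal frame deduced from the chart by the Gram--Schmidt process. We use the same norms on $\Mt_N$. By Lemma \ref{approx}, the Schauder estimates are uniform:
\begin{equation}\label{schauder}
\|u\|_{2,1/4}\leq C\big(\|P_iu\|_{0,9/4}+\sup\rho^{1/4}|u|\big).
\end{equation}

\begin{prop}\label{linear}
For $N$ large, the operators $P_1$, $P_2$, $P_3$ of $(M_N,g_N)$ satisfy
\[ \|u\|_{2,1/4}\leq C\,\|P_iu\|_{0,9/4}. \]
The estimate for $P_1$ also holds on $\Mt_N$.
\end{prop}

\begin{proof}
Suppose not. Along a sequence $N\to\infty$, there are sections $u_N$ with $\|u_N\|_{2,1/4}=1$ and $\|P_iu_N\|_{0,9/4}\to0$. By (\ref{schauder}), there are points $p_N$ at which $\rho^{1/4}|u_N|$ is bounded below by a positive constant. Put $\rho_N=\rho(p_N)$. After extracting a subsequence, we are in one of three cases. In each of them we extract further, to obtain a non zero limit in the $C^2_{\rm loc}$ topology.

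We shall twice use the following remark. Suppose $u$ solves a linear elliptic equation of order two, with smooth coefficients, away from a submanifold of codimension 3, and that $|u|\leq Cd^{-1/4}$, where $d$ is the distance to the submanifold. Then $u$ extends to a smooth solution. Indeed, cutting off a test function at distance $d_0$ produces an error at most $Cd_0^{-2}d_0^{3-1/4}$. This tends to zero with $d_0$, so $u$ is a solution in the sense of distributions.

\smallskip
\noindent(i) \emph{$\rho_N$ is bounded below.} Lift $u_N$ to the circle bundle over a compact subset of $B^\circ$. For $N$ large the metric there is $g_{\rm out}$, and $u_N$ takes its values in the pull-back of a fixed bundle associated with $E$. In the coordinates (\ref{local}), the metrics converge smoothly to $g$. The sections $u_N$ are bounded in $C^{2,1/2}$, and they are periodic in $z$ with a period tending to zero. So the limit is independent of $z$. It is a $\sigma$-invariant section over $B^\circ$, that is, an $O(2)$-invariant section $u$ on the complement in $M$ of the preimage of $\Sigma$. It satisfies $P_iu=0$ and $|u|\leq C\rho^{-1/4}$. By the remark it extends to $M$, which contradicts Proposition \ref{nondeg}.

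\smallskip
\noindent(ii) \emph{$\rho_N\to0$ and $\rho_N/\eps\to\infty$.} Then $p_N$ lies in the neck, above a point $y_N\in\Sigma$, and we may assume that $y_N$ converges. Lift $u_N$ to the circle bundle over the punctured tube, near $y_N$. There $(dy,dx,\eps\vartheta)$ is a global coframe. We orthonormalize it and lift it to the spin structure; this is possible since the latter is pulled back from that of $E$ over a ball of $B$. Use normal coordinates $y$ centred at $y_N$, and divide $y$, $x$ and $z$ by $\rho_N$.

By (\ref{neck}), the metrics $\rho_N^{-2}g_N$ converge to a flat metric, for which the limit coframe is parallel. The period in $z$ tends to zero, and so do the rescaled lower order terms $P_i-\Delta$. The components of $\rho_N^{1/4}u_N$ therefore converge to harmonic functions on $\RM^2\times(\RM^3\setminus0)$, not all zero, bounded by $C|x|^{-1/4}$. By the remark they are harmonic on $\RM^5$. Their averages on balls of radius $T$ are at most $CT^{-1/4}$, so they vanish by the mean value property. This is a contradiction.

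\smallskip
\noindent(iii) \emph{$\rho_N/\eps$ is bounded.} Then $p_N$ lies above some $y_N\in\Sigma$, and $r(p_N)$ is bounded. Based at $p_N$, the metrics $(\eps\ell(y_N))^{-2}g_N$ converge smoothly to $\RM^2\times\A$, or to $\RM^2\times\At$ in the case of $\Mt_N$. By Lemma \ref{spin}, the spin structure of the limit is the one used in section 4. The sections $\eps^{1/4}u_N$ converge to a non zero solution of $\Delta u=0$ with $|u|\leq Cr^{-1/4}$. This contradicts Proposition \ref{liouville}.
\end{proof}

\subsection{The Einstein equation}

\begin{prop}\label{einstein}
For $N$ large, there is a smooth metric $\gamma_N=g_N+h$ on $M_N$ such that
\[ \Ric(\gamma_N)=5\gamma_N,\qquad\|h\|_{2,0}\leq C\eps^{1/4}. \]
Its lift to $\Mt_N$ has no non zero Killing field.
\end{prop}

\begin{proof}
For a metric $\gamma$, let $\delta_\gamma^*$ be the symmetrized covariant derivative of 1-forms, $\delta_\gamma$ its adjoint, and $\mathcal B_\gamma=\delta_\gamma+\frac12d\,\tr_\gamma$ the Bianchi operator. Set
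\[ \Phi(h)=\Ric(g_N+h)-5(g_N+h)+\delta^*_{g_N+h}\mathcal B_{g_N}h. \]
The variation of the Ricci tensor is $\frac12\Delta h-\delta^*\mathcal Bh$ \cite[1.174]{be}. So
\[ \Phi(h)=\Phi(0)+\tfrac12P_2h+\mathcal R(h), \]
where $\mathcal R$ vanishes to second order at $0$. By Lemma \ref{approx}, $\|\Phi(0)\|_{0,9/4}\leq C\eps^{1/2}$. In the charts, $\rho(p)^2\mathcal R(h)$ is a smooth function of the components of $h$ and of their first two derivatives, with uniform bounds. Hence, for $\|h\|_{2,0}$ and $\|h'\|_{2,0}$ small,
\[ \|\mathcal R(h)-\mathcal R(h')\|_{0,9/4}\leq C\big(\|h\|_{2,0}+\|h'\|_{2,0}\big)\|h-h'\|_{2,1/4}. \]
Moreover $\|h\|_{2,0}\leq C\eps^{-1/4}\|h\|_{2,1/4}$.

The operator $P_2$ is elliptic and self-adjoint, so by Proposition \ref{linear} it has a uniformly bounded inverse. For a large constant $C_1$, and then for $N$ large, the map
\[ h\longmapsto-2P_2^{-1}\big(\Phi(0)+\mathcal R(h)\big) \]
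preserves the ball $\|h\|_{2,1/4}\leq C_1\eps^{1/2}$, and has Lipschitz constant at most $C\eps^{1/4}$ on it. Its fixed point satisfies $\Phi(h)=0$ and $\|h\|_{2,0}\leq C\eps^{1/4}$. It is smooth by elliptic regularity.

Let $\gamma=g_N+h$ and $\zeta=\mathcal B_{g_N}h$. The operator $\mathcal B_\gamma$ annihilates $\gamma$ and $\Ric(\gamma)$. Applying it to $\Phi(h)=0$, we see that $\zeta$ is in the kernel of
\[ 2\mathcal B_\gamma\delta^*_\gamma=\nabla^*\nabla-\Ric(\gamma), \]
where $\nabla$ is the connection of $\gamma$. By Lemma \ref{approx} and the bound on $h$, this operator differs from the operator $P_1$ of $g_N$ by at most $C\eps^{1/4}$, in the operator norm from $\|\cdot\|_{2,1/4}$ to $\|\cdot\|_{0,9/4}$. By Proposition \ref{linear} it is injective for $N$ large, even on $\Mt_N$. So $\zeta=0$ and $\gamma$ is Einstein. Moreover $\delta_\gamma^*$ is injective on $\Mt_N$, which means that there is no non zero Killing field.
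\end{proof}

\section{Killing spinors}

We now work with the Einstein metric $\gamma_N$. We identify its tensor and spinor bundles with those of $g_N$ by means of the positive symmetric isometry between the two metrics. The coefficients of $P_3$ involve at most two derivatives of the metric. So the operators $P_3$ of the two metrics differ by at most $C\eps^{1/4}$ in operator norm, and for $N$ large
\begin{equation}\label{gap}
\|u\|_{2,1/4}\leq C\,\|P_3u\|_{0,9/4}\qquad\text{on }(M_N,\gamma_N).
\end{equation}

Let $\mu_N\geq0$ be the lowest eigenvalue of $\nh^*\nh$ on the spinors of $(M_N,\gamma_N)$.

\begin{lemm}\label{small}
We have $\mu_N\leq C\eps^{1/2}$.
\end{lemm}

\begin{proof}
The unit spinor $\psi_0$ is defined on the region $\rho\geq2\sqrt\eps$. In the charts of this region, $\gamma_N$ differs from $g$ by at most $C\eps^{1/4}$ in the rescaled $C^2$ norm, by Lemma \ref{approx} and Proposition \ref{einstein}. By (\ref{local}), the spinor $\psi_0$ is the image of the $\nh$-parallel spinor of $g$ under a bundle isometry which is equally close to the identity. Hence $|\nh\psi_0|\leq C\eps^{1/4}\rho^{-1}$.

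Take $\psi=\chi(\rho/2\sqrt\eps)\,\psi_0$ as a test spinor. On its support, the volume measure projects to a measure comparable to $\eps$ times that of $B/\sigma$. As $\Sigma$ has codimension 3, the function $\rho^{-2}$ is integrable on $B$, and the set $\{\rho\leq4\sqrt\eps\}$ has volume at most $C\eps^{3/2}$ in $B$. Therefore
\[ \int|\psi|^2\geq\eps/C,\qquad\int|\nh\psi|^2\leq C\eps\big(\eps^{1/2}+\eps^{-1}\eps^{3/2}\big).\qedhere \]
\end{proof}

\begin{prop}\label{killing}
For $N$ large, the cone over $(M_N,\gamma_N)$ has a non zero parallel spinor.
\end{prop}

\begin{proof}
Let $\psi\neq0$ be an eigenspinor for $\mu_N$, and let $\nu\geq0$ be given by $\nu(\nu+5)=\mu_N$. The cone is Ricci-flat, since $\Ric(\gamma_N)=5\gamma_N$. By Lemma \ref{commute} and (\ref{cone}), the spinor $s^\nu\psi$ is harmonic, and so is its covariant derivative. The latter has degree $\nu-1$; write it $s^{\nu-1}u$. By (\ref{cone}) again, $\Dh u=(\nu-1)(\nu+4)u$, that is,
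\[ P_3u=\nu(\nu+3)\,u. \]
Since $\rho$ is bounded and $\nu(\nu+3)\leq\mu_N$, the estimate (\ref{gap}) gives
\[ \|u\|_{2,1/4}\leq C\mu_N\|u\|_{2,1/4}. \]
By Lemma \ref{small}, $u=0$ for $N$ large. So $s^\nu\psi$ is parallel.
\end{proof}

\begin{proof}[Proof of Theorems \ref{precise} and \ref{main}]
By Proposition \ref{killing} and Theorem \ref{spinor}, the metric $\gamma_N$ is nearly K\"ahler. By Proposition \ref{topology}, $\Mt_N$ is the universal cover of $M_N$ and (iii) holds. Assertion (i) is part of Proposition \ref{einstein}.

The fibres of $\Yt_N\to B^\circ/\sigma$ have length $4\pi\eps\ell$ for $g_{\rm out}$, and those of $M\to B$ have length $2\pi\ell$. So $(\Yt_N,g_{\rm out})$ has volume $\eps\Vol(M)$. The region $\rho\leq2\sqrt\eps$, and the part of $\Yt_N$ which it replaces, have volume at most $C\eps^{5/2}$. Since $|\gamma_N-g_N|\leq C\eps^{1/4}$, assertion (ii) follows.

For Theorem \ref{main}, take $N\equiv2\pmod4$, and extract a subsequence along which the volumes decrease strictly. The metrics have the same Einstein constant, so they are pairwise non homothetic. Their isometry groups are compact Lie groups of dimension zero, hence finite. Their cones have holonomy $G_2$ by Theorem \ref{spinor}.
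\end{proof}

\section{Conclusion}

The third class in Nagy's decomposition is thus very different from the first. Nearly K\"ahler 6-manifolds satisfy no finiteness or compactness theorem, even when the underlying manifold is fixed. Nor can they all be reached by imposing a continuous symmetry. In fact, our metrics are analytic and live on simply connected manifolds, so they do not even have local Killing fields \cite{no}.

The 3-symmetric structure still plays an essential part in the proof. Its canonical Hermitian connection is the normal connection \cite{bu2}, and this is what makes the Laplacian a Casimir operator in Theorem \ref{spectrum}. The method also needs a free circle action. The three other homogeneous examples have positive Euler characteristic, so they have no such action, and we do not know whether $S^6$, $\CM P(3)$ or $SU(3)/T^2$ carries infinitely many nearly K\"ahler metrics.

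\end{document}
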